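\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\hch}{\widehat{\operatorname{ch}}}
\newcommand{\hTd}{\widehat{\operatorname{Td}}}
\newcommand{\hCH}{\widehat{\operatorname{CH}}}
\newcommand{\hdeg}{\operatorname{\widehat{deg}}}
\newcommand{\pair}[2]{\bigl\langle #1\bigm| #2\bigr\rangle}

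\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{An arithmetic Riemann-Roch theorem for orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the determinant of cohomology of an arithmetic orbifold, with its Quillen metric, as an arithmetic intersection product on the inertia stack. This is the Arakelov-theoretic form of Kawasaki's theorem. It extends the Gillet-Soul\'e and K\"ohler-Roessler formulas to orbifolds that are not global quotients. We deduce it from a uniqueness theorem, which shows that compatibility with closed embeddings forces the general Riemann-Roch formula.
\end{abstract}

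\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Riemann-Roch, Analytic Torsion, and Orbifolds}

For a holomorphic vector bundle $E$ on a compact complex orbifold $X$, Kawasaki \cite{Kaw79} proved that
\begin{equation}\label{eq:kawasaki}
\chi(X,E)=\int_{IX}\ch_\mu(E)\Td_\mu(TX).
\end{equation}
Here $IX$ is the inertia orbifold. Its points are pairs $(x,g)$ with $g\in\Aut(x)$, and the subscript $\mu$ indicates that the characteristic classes are weighted by the eigenvalues of $g$. To\"en \cite{Toe99} gave a Grothendieck-Riemann-Roch version for algebraic Deligne-Mumford stacks. In the analytic category, Bismut-Shen-Wei \cite{BSW23} proved the Riemann-Roch-Grothendieck formula in Bott-Chern cohomology for compact manifolds, and Xu \cite{Xu25} made it equivariant for finite groups. Q.~Ma, Tang, Tseng, and Wei \cite{MTTW25} treated embeddings of general compact complex orbifolds and used the embedding formula to characterize the orbifold Chern character.

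Bott-Chern cohomology discards the $\partial\bar\partial$-exact terms through which characteristic forms depend on metrics. Arakelov geometry keeps them, and the Riemann-Roch theorem then computes a spectral invariant, the holomorphic analytic torsion. For a regular scheme $X$, flat and projective over $\Z$, with a K\"ahler metric and a Hermitian bundle $\overline E$, the theorem of Gillet-Soul\'e \cite{GS92} reads
\begin{equation}\label{eq:GS}
\widehat\chi(X,\overline E)=\hdeg\bigl(\hch(\overline E)\hTd(\overline{T})\bigr)-\frac12\int_{X(\C)}\ch(E)\Td(T)R(T).
\end{equation}
The left side is the arithmetic degree of the determinant of cohomology for the Quillen metric. The class $R$ involves derivatives of the Riemann zeta function. The main analytic ingredient is the immersion formula of Bismut-Lebeau \cite{BL91}. For higher degrees and general projective morphisms of schemes, see \cite{GRS08,BFL14}.

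Bismut \cite{Bis95} proved an equivariant immersion formula. From it K\"ohler-Roessler \cite{KR01} derived an arithmetic fixed point theorem for actions of $\mu_n$, later made relative by S.~Tang \cite{Tan12}. After averaging over the group, these results handle the quotients $[M/\mu_n]$. For general orbifolds, X.~Ma \cite{Ma05} constructed the Quillen metric and proved its anomaly and immersion formulas, and Gillet \cite{Gil09} developed arithmetic intersection theory on Deligne-Mumford stacks. Freixas i Montplet and von Pippich \cite{FvP20} obtained a Riemann-Roch isometry for hyperbolic orbicurves, with cusps allowed.

\subsection{Context and purpose}

Our aim is to prove the common refinement of \eqref{eq:kawasaki} and \eqref{eq:GS}, in every dimension and without assuming a presentation by a finite group action. To the best of our knowledge, no such formula has been established before.

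The proof of \eqref{eq:GS} embeds $X$ into projective space, where the torsion is known. This step does not carry over. Embeddings preserve stabilizers, so an orbifold has to be embedded into another orbifold whose torsion is equally unknown. One can cover an orbifold by a manifold, but the cover is ramified in general, and it does not identify the spectra. In the graph factorization proposed in \cite{MTTW25}, the same difficulty appears as the need for a separate theorem on projections.

We show that in the algebraic setting no separate theorem is needed. Closed, stabilizer-preserving embeddings already control projections, ramified covers, and changes of isotropy.

\subsection{Main results}

Fix a regular integral scheme $S$, flat and quasi-projective over $\Z$. Data on $S(\C)$, or over it, are given \emph{generically} if they are given over $U(\C)$ for some dense open subscheme $U\subset S$. The phrase ``for general $b\in S(\C)$'' has the same meaning. Let $\mathcal F(S)$ be the space of generically defined complex-valued functions on $S(\C)$, and put
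\[
\widehat A(S)=\frac{(\operatorname{Div}(S)\otimes\overline\Q)\oplus\mathcal F(S)}
{\overline\Q\text{-span of }\{(\dv\varphi,-\log|\varphi|^2):\varphi\in\Q(S)^\times\}}.
\]
The arithmetic Chow group $\hCH{}^1(S)_\Q$ maps naturally to this group.

An \emph{arithmetic orbifold} $f\colon\cX\to S$ is a regular proper tame stack with enough vector bundles and with K\"ahler general fibers $X_b$; see Definition \ref{def:orbifold}. Singular fibers are allowed, and so are stabilizers such as $\mu_p$ in characteristic $p$. A Hermitian bundle $\overline E$ on $\cX$ has a class
\[
\widehat\lambda(\overline E)=(\dv\ell,-\log\|\ell\|_Q^2)\in\widehat A(S),
\]
where $\ell$ is a nonzero rational section of $\det Rf_*E$ and $\|\cdot\|_Q$ is the Quillen metric. Let $I\cX$ be the cyclotomic inertia stack and $T_f$ the tangent complex. We write $\langle\,\cdot\mid I\cX\rangle$ for the codimension one part of the arithmetic direct image from $I\cX$ to $S$.

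\begin{thm}\label{thm:main}
Let $f\colon\cX\to S$ be an arithmetic orbifold whose general complex fibers are effective, or are quotients of manifolds by finite groups. Fix K\"ahler metrics on these fibers. For every Hermitian vector bundle $\overline E$ on $\cX$,
\begin{equation}\label{eq:main}
\widehat\lambda(\overline E)=\pair{\hch_\mu(\overline E)\hTd_\mu(\overline T_f)}{I\cX}
-\Bigl(0,\int_{IX_b}\ch_\mu(E)\Td_\mu(TX_b)R_\mu(TX_b)\Bigr)
\end{equation}
in $\widehat A(S)$, where $R_\mu$ is Bismut's equivariant $R$-class.
\end{thm}

For $S=\Spec\Z$, the map $\hdeg(\sum n_p[p],c)=\sum n_p\log p+c/2$ identifies $\widehat A(S)$ with $\C$. Write $\widehat\chi=\hdeg\widehat\lambda$, and let $\zeta_q$ be the spectral zeta function of the Dolbeault Laplacian on $E$-valued $(0,q)$-forms. Then
\[
\widehat\chi(\cX,\overline E)=\hdeg\bigl(\det R\Gamma(\cX,E),\|\cdot\|_{L^2}\bigr)+\frac12\sum_q(-1)^qq\,\zeta_q'(0).
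\]

\begin{coro}\label{cor:numerical}
If $S=\Spec\Z$ in Theorem \ref{thm:main} and $X=\cX(\C)$, then
\[
\widehat\chi(\cX,\overline E)=\hdeg\pair{\hch_\mu(\overline E)\hTd_\mu(\overline T_f)}{I\cX}
-\frac12\int_{IX}\ch_\mu(E)\Td_\mu(TX)R_\mu(TX).
\]
Over $\Z[1/N]$ the same identity holds modulo $\sum_{p\mid N}\overline\Q\log p$.
\end{coro}

The corollary applies, for suitable $N$, to every smooth proper effective Deligne-Mumford stack over a number field with projective coarse space. For schemes it is \eqref{eq:GS}. For $[M/\mu_n]$, Fourier inversion on the characters of $\mu_n$ turns it into the arithmetic degree form of the K\"ohler-Roessler formula. Neither of these two theorems is used in the proof.

The second result explains why embeddings suffice. Let $K(\cX)$ be the Grothendieck group of $\cX$. The word \emph{admissible} refers to the hypothesis on the fibers in Theorem \ref{thm:main}; see Definition \ref{def:admissible}.

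\begin{thm}\label{thm:unique}
Let $A$ be a $\Q$-vector space. Suppose that a homomorphism $\delta_\cX\colon K(\cX)\to A$ is given for every admissible arithmetic orbifold $\cX$ over $S$, and that
\begin{enumerate}
\item $\delta_\cX\circ i_*=\delta_\cY$ for every admissible closed embedding $i\colon\cY\to\cX$;
\item $\delta_{S\times B\mu_n}=0$ for every $n\ge1$.
\end{enumerate}
Then $\delta_\cX=0$ for every $\cX$.
\end{thm}

\subsection{Construction and proof strategy}

We define intersection products on $I\cX$ by pulling back to regular alterations. Let $\delta_\cX$ be the difference between the two sides of \eqref{eq:main}. The analytic theorems of X.~Ma and Bismut show that $\delta_\cX$ is a homomorphism on $K(\cX)$. Together with deformation to the normal cone, they show that it is compatible with closed embeddings. A direct calculation shows that it vanishes on $S\times B\mu_n$. Thus Theorem \ref{thm:main} follows from Theorem \ref{thm:unique}.

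The main new step is Proposition \ref{prop:representable}. Given a representable map $\cY\to\cX$, we embed $\cY$ in a projective bundle $\PP(V)$ over $\cX$, using a line bundle that comes from the \emph{coarse space} of $\cY$. With this choice, every class coming from $\cY$ is killed by a power of $1-[\cO(-1)]$. Inside $\PP(V\oplus\cO^m)$, such a class can be moved from $\PP(V)$ to the disjoint substack $\PP(\cO^m)=\cX\times\PP^{m-1}$. Veronese embeddings then reduce this product to $\cX$. The observation that the embedding formula determines the case of projective space is due to Bost \cite{Bos98}.

Finally, Artin induction shows that $K(\cX)_\Q$ is spanned by direct images from stacks $Y\times B\mu_n$ with $Y$ a scheme. This use of cyclic subgroups follows the ideas of \cite{Toe99,VV02}.

\subsection{Outlook and organization}

Like \cite{GS92}, Theorem \ref{thm:main} concerns codimension one on the base. We do not treat higher analytic torsion forms, and when $\dim S(\C)>0$ we compare metrics only over a dense Zariski open subset. The hypothesis on the general fibers is needed only in order to quote Theorem \ref{thm:analytic}. Tameness is essential; see Remark \ref{rmk:wild}.

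Section \ref{sec:stacks} contains the facts about stacks. Sections \ref{sec:classes} and \ref{sec:quillen} set up the two sides of \eqref{eq:main}. Section \ref{sec:embeddings} treats embeddings, and Section \ref{sec:proof} proves both theorems. Section \ref{sec:example} works out weighted projective lines. The appendix proves the version of Artin induction that we use.

\section{A review of tame stacks and their inertia}\label{sec:stacks}

This section fixes the class of stacks, describes their inertia, and finds generators for their Grothendieck groups.

\subsection{Arithmetic orbifolds}

\begin{defi}\label{def:orbifold}
An \emph{arithmetic orbifold} is an algebraic stack $\cX$ with finite diagonal, together with a proper morphism $f\colon\cX\to S$, such that
\begin{enumerate}
\item $\cX$ is regular;
\item $\cX$ is tame in the sense of \cite{AOV08}, that is, its geometric stabilizers are linearly reductive;
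\item every coherent sheaf on $\cX$ is a quotient of a vector bundle;
\item generically, the complex fibers $X_b$ admit K\"ahler metrics depending smoothly on $b$.
\end{enumerate}
\end{defi}

By generic smoothness, $X_b$ is a compact complex orbifold for general $b$. It is empty if $\cX$ does not dominate $S$, and we allow this.

\begin{defi}\label{def:admissible}
An arithmetic orbifold is of \emph{type} (E) if its general fibers are effective, and of \emph{type} (Q) if they are quotients of compact complex manifolds by finite groups. It is \emph{admissible} if it is of one of these types. A representable $S$-morphism $\cY\to\cX$ of arithmetic orbifolds is \emph{admissible} if both are of type (E), or if $\cX$ is of type (Q). In the latter case $\cY$ is of type (Q) too.
\end{defi}

By \cite[Theorem 1.1]{Tot04}, condition (3) is equivalent to the existence of a presentation
\begin{equation}\label{eq:presentation}
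\cX=[P/GL_r],\qquad P\text{ a regular quasi-affine scheme}.
\end{equation}
By \cite[Theorem 1.2]{Tot04}, a smooth proper effective Deligne-Mumford stack over a number field with projective coarse space has such a presentation. Spreading it out gives an arithmetic orbifold over some $\Z[1/N]$.

We write $\PP(V)$ for the bundle of lines in a vector bundle $V$. A projective bundle over an arithmetic orbifold is an arithmetic orbifold, and it inherits either type. To obtain K\"ahler forms, add to $c_1(\cO(1))$ a large multiple, depending smoothly on $b$, of the K\"ahler form of $X_b$. Regular closed substacks of arithmetic orbifolds are again arithmetic orbifolds. So are blow-ups along them, which embed in projective bundles by (3).

By (1) and (3), vector bundles and coherent sheaves have the same Grothendieck group $K(\cX)$. Put $p_V(t)=\sum_i(-1)^i[\Lambda^iV^*]t^i$. The projective bundle theorem \cite{Tho87} gives
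\begin{equation}\label{eq:projbundle}
K(\PP(V))=K(\cX)[t]/(p_V(t)),\qquad t=[\cO(-1)].
\end{equation}
The substack $\PP(V)\subset\PP(V\oplus V')$ is the zero locus of a regular section of $V'(1)$. Direct image along this embedding is therefore multiplication by $p_{V'}(t)$.

\subsection{Cyclotomic inertia}

Following \cite{AGV08}, let $I_n\cX$ be the stack of pairs $(x,\phi)$, where $\phi\colon\mu_n\to\Aut(x)$ is a monomorphism, and put $I\cX=\coprod_{n\ge1}I_n\cX$. For a scheme $Z$, a morphism $Z\to I_n\cX$ is the same as a representable morphism $Z\times B\mu_n\to\cX$. Hence the pullback to $I_n\cX$ of a vector bundle or perfect complex $V$ splits into weight spaces $V_j$, $j\in\Z/n$.

The assignment $\phi\mapsto g=\phi(e^{2\pi i/n})$ identifies the complex fiber of $I\cX$ with the inertia orbifold $IX_b$. The element $g$ acts on $V_j$ by $z_j=e^{2\pi ij/n}$.

\begin{lemma}\label{lem:inertia}
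Let $\cX$ be an arithmetic orbifold.
\begin{enumerate}
\item The stack $I\cX$ is regular and finite over $\cX$.
\item Let $s$ be a regular section of a vector bundle $W$ whose zero locus $\cY$ is regular. Its pullback to $I\cX$ is a regular section $s_0$ of $W_0$, with zero locus $I\cY$.
\item For a vector bundle $V$, we have $I_n\PP(V)=\coprod_j\PP(V_j)$ over $I_n\cX$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orders of the stabilizers are bounded, so only finitely many $n$ occur. From \eqref{eq:presentation} we obtain
\[
I_n\cX=\coprod_\rho\,[P^\rho/C_\rho].
\]
Here $\rho$ runs through the finitely many types of faithful representations $\mu_n\to GL_r$, and the centralizer $C_\rho$ is a product of general linear groups. At a point $y\in P^\rho$, the completed local ring of $P$ is graded by $\Z/n$. Choose a homogeneous regular system of parameters. The parameters of nonzero weight cut out $P^\rho$. Thus $P^\rho$ is regular, and its cotangent space is $(\mathfrak m_y/\mathfrak m_y^2)_0$.

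Finiteness may be checked fppf locally near a closed point, say of characteristic $p$. By \cite[Theorems 2.16 and 3.2]{AOV08}, the automorphism group scheme is then a closed subgroup of $\Delta\rtimes H$. Here $\Delta$ is diagonalizable of $p$-power order and $H$ is constant of order prime to $p$. We may also assume $\mu_n=\mu_{p^e}\times\Z/m$. Every homomorphism from $\mu_{p^e}$ lands in $\Delta$. So the scheme of homomorphisms from $\mu_n$ is closed in the finite scheme $\operatorname{Hom}(\mu_{p^e},\Delta)\times(\Delta\rtimes H)$. Injectivity is an open and closed condition, since it depends only on the type of $\rho$. This proves (1).

In (2), the section $s$ is invariant under stabilizers, so it has weight zero. Its zero locus is $\cY\times_\cX I\cX=I\cY$. At a zero $y\in P^\rho$, the equivariant map $W^*(y)\to\mathfrak m_y/\mathfrak m_y^2$ is injective. Its weight zero part is then injective, so $s_0$ is regular.

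Part (3) holds because a $\mu_n$-stable line subbundle lies locally in a single weight space.
\end{proof}

\subsection{Generators of the Grothendieck group}

A \emph{test scheme} is a regular integral scheme projective over $S$. A stack with finite diagonal, proper over $S$, has a finite surjective cover by a scheme \cite[Theorem 2.7]{EHKV01}. By de Jong's theorem \cite{dJ96}, each of its integral closed substacks $\cC$ therefore receives a proper, surjective, generically finite morphism $q\colon Z\to\cC$ from a test scheme. We call $q$ a \emph{regular alteration}. It is representable, and its degree is the generic rank of $q_*\cO_Z$. For example, $S\to S\times B\mu_n$ has degree $n$.

\begin{prop}\label{prop:generators}
For an arithmetic orbifold $\cX$, the space $K(\cX)_\Q$ is spanned by the derived direct images $h_!\eta$, where $Y$ is a test scheme, $h\colon Y\times B\mu_n\to\cX$ is representable, and $\eta\in K(Y\times B\mu_n)$.
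\end{prop}

\begin{proof}
We use Noetherian induction on the support of a coherent sheaf $F$. By d\'evissage, we may assume that $F$ is a sheaf on an integral closed substack $\cZ$. Let $k$ be the function field of the coarse space of $\cZ$, and let $\cG\to\Spec k$ be the generic gerbe. The kernel of the restriction $G_0(\cZ)\to G_0(\cG)$ is generated by sheaves with smaller support. It is thus enough to obtain $[F|_\cG]$ rationally from maps $h$ that factor through $\cZ$.

Over $\overline k$, the gerbe $\cG$ becomes $BG$ for a finite linearly reductive group scheme $G$. By Lemma \ref{lem:artin}, the pullback of $[F|_\cG]$ is a rational combination of representations induced from characters of subgroups $\mu_n\subset G$. This relation is defined over a finite extension $k'/k$. Pulling back to $k'$ and pushing forward multiplies by $[k':k]$. Hence $[F|_\cG]$ is a rational combination of classes $u_*\psi$, with $u\colon B\mu_{n,k'}\to\cG$ representable and $\psi$ a character.

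Each $u$ is a $k'$-point of $\cZ\times_\cX I_n\cX$, which is proper over $S$ by Lemma \ref{lem:inertia}. After a finite field extension, lift this point to a finite cover by a scheme. Normalize its closure in the extended field and apply de Jong's theorem. We obtain a test scheme $Y$, with function field $k''$ finite over $k'$, and a representable map $h\colon Y\times B\mu_n\to\cZ$ extending $u_{k''}$. The restriction of $h_!\psi$ to $\cG$ is $[k'':k']\,u_*\psi$, as required.
\end{proof}

\section{Arithmetic characteristic classes on the inertia stack}\label{sec:classes}

In this section we define the right side of \eqref{eq:main}. We use the arithmetic Chow rings and characteristic classes of \cite{GS90a,GS90b}, with $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\widehat c_1(\overline L)=(\dv s,-\log\|s\|^2)$. The curvature form of a class $\alpha$ is $\omega(\alpha)$, and $a(\beta)=(0,\beta)$.

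\subsection{Test schemes}

For a test scheme $Z$, let $\hCH(Z)$ be the arithmetic Chow ring tensored with $\overline\Q$. If $Z$ has positive characteristic, this means the ordinary Chow ring. Some of our metrics are defined only generically, so we enlarge this ring. We adjoin elements $a(\beta)$ for all generically defined complex $(p,p)$-forms $\beta$, taken modulo $\operatorname{im}\partial+\operatorname{im}\bar\partial$, and identify each existing class $a(\beta)$ with its restriction. The rules
\[
a(\beta)\alpha=a(\beta\wedge\omega(\alpha)),\qquad\omega(a(\beta))=dd^c\beta
\]
make the result a graded ring $\hCH(Z/S)$, contravariant in $Z$.

Let $\pi\colon Z\to S$ be the structure map and $C\subset Z$ an integral closed subscheme. For $\alpha\in\hCH(Z)$, represent the component of codimension $\dim C-\dim S+1$ by $(D,g_D)$, with $D_\Q$ meeting $C_\Q$ properly. Put
\[
\pair{\alpha}{C}=\bigl(\pi_*(D\cdot C),\ \pi_*(g_D\wedge\delta_C)\bigr)\in\widehat A(S).
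\]
The second entry is generically a smooth function, since its $dd^c$ is generically smooth. Extend the pairing linearly to cycles, and to $\hCH(Z/S)$ by
\begin{equation}\label{eq:forms}
\pair{a(\beta)}{C}=\Bigl(0,\int_{C_b}\beta\Bigr).
\end{equation}
Over a number ring this is the height pairing of \cite[\S2.3]{BoGS94}. In general it is the codimension one part of $\pi_*(\alpha\cdot(C,0))$ in the theory of cycles with arbitrary currents \cite[\S2]{KM01}. We use two standard properties. In positive characteristic, both are statements of ordinary intersection theory.

First, for a morphism $q$ of test schemes there is the projection formula
\begin{equation}\label{eq:projection}
\pair{q^*\alpha}{C}=\pair{\alpha}{q_*C}.
\end{equation}
Second, let $\overline W$ be a bundle with an everywhere defined, conjugation invariant metric, and let $s$ be a regular section with zero scheme $Z(s)$. Assume either that $\rk W=1$, or that $Z(s)$ is regular and is flat over $\Z$ when $Z$ is. Then $\widehat c_{\mathrm{top}}(\overline W)=(Z(s),\gamma(s))$, where $\gamma(s)$ is the Euler-Green current \cite[\S\S3--4]{BGS90}. This current is the pullback by $s$ of a locally integrable form on the total space of $W$. In rank one it is $-\log\|s\|^2$, and in rank zero we set it equal to zero. Thus
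\begin{equation}\label{eq:euler}
\pair{\widehat c_{\mathrm{top}}(\overline W)\alpha}{Z}=\pair{\alpha}{Z(s)}+\Bigl(0,\int_{Z_b}\gamma(s)\,\omega(\alpha)\Bigr).
\end{equation}

A \emph{Hermitian complex} $\overline V$ is a perfect complex that is generically a vector bundle in degree zero, together with a generically defined metric on that bundle. To define its Chern character, represent $V$ by a bounded complex of bundles $V^i$ and choose metrics on them. Then $\hch(\overline V)$ is $\sum(-1)^i\hch(\overline V{}^i)$, corrected by the Bott-Chern class that compares this complex generically with its metrized cohomology. The result is independent of the choices and commutes with pullback; see \cite[\S2.6]{GS92} and \cite{BFL12}. Other characteristic classes $\widehat\phi$ are given by the usual expressions in the rank and the components of $\hch$. A distinguished triangle $V'\to V\to V''$ of Hermitian complexes is generically a short exact sequence, and
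\begin{equation}\label{eq:BC}
\widehat\phi(\overline V)-\widehat\phi(\overline V{}'\oplus\overline V{}'')=a(\widetilde\phi).
\end{equation}
Here $\widetilde\phi$ is the Bott-Chern class, normalized by $dd^c\widetilde\phi=\phi(\overline V)-\phi(\overline V{}'\oplus\overline V{}'')$. The case $V''=0$ describes a change of metric.

\subsection{Passage to stacks}

Let $\cZ$ be a regular stack with finite diagonal, proper over $S$.

\begin{defi}
A \emph{class} $\alpha$ on $\cZ$ is a family of elements $q^*\alpha\in\hCH(Z/S)$, one for each $S$-morphism $q\colon Z\to\cZ$ from a test scheme. We require that the family be compatible with pullback and that its curvature forms come from a generically defined form $\omega(\alpha)$ on $\cZ(\C)$. For an integral closed substack $\cC\subset\cZ$ with a regular alteration $q\colon Z\to\cC$, put
\[
\pair{\alpha}{\cC}=\frac1{\deg q}\pair{q^*\alpha}{Z}.
\]
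We write $\langle\alpha\mid\cZ\rangle$ for the sum over the components of $\cZ$.
\end{defi}

Any two regular alterations are dominated by a third, so \eqref{eq:projection} shows that the definition does not depend on $q$. Formula \eqref{eq:forms} holds on $\cZ$, with the orbifold integral on the right.

Formula \eqref{eq:projection} also holds for a morphism $q\colon Z\to\cZ$ from a test scheme and an integral subscheme $C\subset Z$. Indeed, choose a regular alteration of $q(C)$, and a regular alteration of $C$ that maps to it. Then apply \eqref{eq:projection} to this map and use the multiplicativity of degrees.

\begin{lemma}\label{lem:divisor}
Formula \eqref{eq:euler} holds on $\cZ$ for a regular section $s$ of a line bundle.
\end{lemma}

\begin{proof}
We may assume that $\cZ$ is connected. Let $q\colon Z\to\cZ$ be a regular alteration. Then $q_*\dv(q^*s)=(\deg q)\dv(s)$. This identity of cycles can be checked on a smooth atlas, where it is \cite[Proposition 1.4]{Ful98}. Apply \eqref{eq:euler} on $Z$, use the projection formula, and divide by $\deg q$.
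\end{proof}

\subsection{Chern character, Todd class, and $R$-class}

Let $\overline V$ be a Hermitian complex on an arithmetic orbifold $\cX$. Its weight spaces on $I_n\cX$ are mutually orthogonal Hermitian complexes.

\begin{defi}
On $I_n\cX$ we put
\[
\hch_\mu(\overline V)=\sum_jz_j\,\hch(\overline V_j),\qquad
\hTd_\mu(\overline V)=\hTd(\overline V_0)\prod_{j\ne0}\widehat\phi_j(\overline V_j),
\]
where $\phi_j$ is the multiplicative class attached to the series $(1-z_j^{-1}e^{-x})^{-1}$. The curvature forms of these classes are denoted by $\ch_\mu(\overline V)$ and $\Td_\mu(\overline V)$.
\end{defi}

Arithmetic Chern characters of duals, tensor products, and exterior powers obey the usual formulas \cite{GS90b}. Hence, for a Hermitian bundle $\overline W$,
\begin{equation}\label{eq:koszulclass}
\sum_i(-1)^i\hch_\mu(\Lambda^i\overline W{}^*)=\widehat c_{\mathrm{top}}(\overline W_0)\,\hTd_\mu(\overline W)^{-1}.
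\end{equation}

The morphism $P\to S$ in \eqref{eq:presentation} is a local complete intersection, because both schemes are regular. So the cotangent complex of $f$ is perfect. Its dual $T_f$ is generically the relative tangent bundle, and K\"ahler metrics on the fibers make it a Hermitian complex $\overline T_f$.

For $|z|=1$, let $\zeta(z,u)$ be the meromorphic continuation in $u$ of $\sum_{k\ge1}z^kk^{-u}$, and let a prime denote $\partial/\partial u$. Put
\[
r_k(z)=\zeta'(z,-k)+\zeta(z,-k)\sum_{l=1}^k\frac1{2l},\qquad
R(z,x)=\sum_{k\ge0}\bigl(r_k(z)-(-1)^kr_k(\bar z)\bigr)\frac{x^k}{k!}.
\]
Bismut's class $R_\mu(V)$ \cite{Bis95} is the sum over $j$ of the additive class of $V_j$ attached to $R(z_j,x)$.

\section{Quillen metrics on orbifolds}\label{sec:quillen}

This section records the analytic results on which the proof rests.

Let $X$ be a compact complex orbifold of dimension $d$ with a K\"ahler metric $h$. As in \cite{GS92}, the volume form is $\omega^d/d!$, where $\omega=\frac i{2\pi}\sum h_{\alpha\bar\beta}\,dz_\alpha\wedge d\bar z_\beta$. Integration over a chart $[U/G]$ is $|G|^{-1}\int_U$. For a Hermitian bundle $\overline E$, let $\zeta_q$ be the zeta function of the nonzero eigenvalues of $\bar\partial\bar\partial^*+\bar\partial^*\bar\partial$ on $E$-valued $(0,q)$-forms. The Quillen metric on $\lambda(E)=\bigotimes_q\det H^q(X,E)^{(-1)^q}$ is
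\[
\|\cdot\|_Q^2=\|\cdot\|_{L^2}^2\exp\Bigl(-\sum_q(-1)^qq\,\zeta_q'(0)\Bigr).
\]
For an arithmetic orbifold, $Rf_*E$ is perfect because $\cX$ is proper and tame and $S$ is regular. The fiber of its determinant at a general $b$ is $\lambda(E|_{X_b})$. This defines the class $\widehat\lambda(\overline E)$ of the introduction.

\begin{thm}[X.~Ma \cite{Ma05}, Bismut \cite{Bis95}]\label{thm:analytic}
Let $X$ be a compact K\"ahler orbifold and $i\colon Y\to X$ a smooth closed substack, possibly empty. Assume that $X$ and $Y$ are effective, or that $X$ is a quotient of a manifold by a finite group.
\begin{enumerate}
\item Given two K\"ahler metrics on $X$ and two metrics on $E$, the corresponding Quillen metrics satisfy
\[
-\log\frac{\|\cdot\|_Q^{\prime\,2}}{\|\cdot\|_Q^2}=\int_{IX}\widetilde{\ch_\mu\Td_\mu}.
\]
The integrand is the Bott-Chern class whose $dd^c$ is the primed form $\ch_\mu(E)\Td_\mu(TX)$ minus the unprimed one.
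\item Let $F_\bullet\to i_*E$ be a finite resolution by vector bundles, where $E$ is a bundle on $Y$. Choose K\"ahler metrics on $X$ and $Y$, metrics on $E$ and on the normal bundle $N$, and metrics on $F_\bullet$ satisfying Bismut's assumption \textup{(A)}. The canonical element $\sigma$ of $\bigotimes_k\lambda(F_k)^{(-1)^k}\otimes\lambda(E)^{-1}$ satisfies
\begin{equation}\label{eq:immersion}
\begin{split}
-\log\|\sigma\|_Q^2={}&-\int_{IX}\Td_\mu(\overline{TX})\,T_\mu(\overline F_\bullet)
+\int_{IY}\ch_\mu(\overline E)\frac{\widetilde{\Td}_\mu}{\Td_\mu(\overline N)}\\
&-\int_{IY}\ch_\mu(E)\Td_\mu(TY)R_\mu(N).
\end{split}
\end{equation}
Here $T_\mu(\overline F_\bullet)$ is the equivariant Bott-Chern singular current, and $\widetilde{\Td}_\mu$ is the Bott-Chern class of $0\to TY\to TX|_Y\to N\to0$, normalized as in \eqref{eq:BC}.
\end{enumerate}
\end{thm}

Assumption (A) asks that the canonical isomorphisms $H_k(F_\bullet|_Y)\simeq\Lambda^kN^*\otimes E$ be isometries. The effective case of the theorem consists of the two main results of \cite{Ma05}. The case $X=[M/G]$ is the average over $g\in G$ of the formulas of \cite{Bis95}. In that case the factor $|G|^{-1}$ in our $L^2$ metrics cancels, by additivity of the Euler characteristic. These references work with the inverse of our line $\lambda$, which accounts for the signs on the left.

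We need the current $T_\mu$ in two cases. If $Y=\varnothing$, then $-T_\mu(\overline F_\bullet)$ is the Bott-Chern class of the acyclic complex $F_\bullet$, with $dd^c$ equal to $\sum(-1)^k\ch_\mu(\overline F_k)$.

Next, let $Y$ be the zero locus of a transverse section $s$ of $\overline W$, and give $N\simeq W|_Y$ the metric of $W$. For a Hermitian bundle $\overline E$ on $X$, the Koszul resolution $\Lambda^\bullet\overline W{}^*\otimes\overline E$ of $E|_Y$ satisfies (A), and
\begin{equation}\label{eq:koszulcurrent}
-T_\mu(\Lambda^\bullet\overline W{}^*\otimes\overline E)=\ch_\mu(\overline E)\Td_\mu(\overline W)^{-1}\gamma(s_0)
\quad\text{modulo }\operatorname{im}\partial+\operatorname{im}\bar\partial.
\end{equation}
See \cite[\S3]{BGS90}, and \cite[\S3]{KR01} for the equivariant case. On a fixed locus, the complex is the Koszul complex of $(W_0,s_0)$ tensored with a complex with zero differential, which reduces the equivariant case to the ordinary one. These identities come from natural local transgression formulas, so they hold on orbifolds.

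\section{Riemann-Roch for embeddings}\label{sec:embeddings}

For an admissible arithmetic orbifold $\cX$, let $\delta_\cX(\overline E)\in\widehat A(S)$ be the left side of \eqref{eq:main} minus the right side. In this section we verify the hypotheses of Theorem \ref{thm:unique} for $\delta$.

\subsection{First properties}

\begin{lemma}\label{lem:additive}
The element $\delta_\cX(\overline E)$ is independent of all metrics, and it defines a homomorphism $\delta_\cX\colon K(\cX)\to\widehat A(S)$.
\end{lemma}

\begin{proof}
The term containing $R_\mu$ is cohomological and additive. By \eqref{eq:BC} and \eqref{eq:forms}, a change of metrics changes the other term on the right of \eqref{eq:main} by $(0,\int_{IX_b}\widetilde{\ch_\mu\Td_\mu})$. By Theorem \ref{thm:analytic}(1), the left side changes by the same amount.

For a short exact sequence $F_\bullet$ of bundles, the alternating sum of the right sides is
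\[
\Bigl(0,-\int_{IX_b}\Td_\mu(\overline{TX_b})\,T_\mu(\overline F_\bullet)\Bigr).
\]
The alternating sum of the left sides is $(0,-\log\|\sigma\|_Q^2)$, since $\sigma$ trivializes the product of the determinant lines over all of $S$. These agree by \eqref{eq:immersion} with $Y=\varnothing$.
\end{proof}

\begin{lemma}\label{lem:point}
We have $\delta_{S\times B\mu_n}=0$.
\end{lemma}

\begin{proof}
Write $E=\bigoplus_jE^{(j)}$ according to the characters of $\mu_n$. Then $Rf_*E=E^{(0)}$, and the $L^2$ inner product is $1/n$ times the given one. Hence
\[
\widehat\lambda(\overline E)=\widehat c_1(\overline E{}^{(0)})+(0,\rk E^{(0)}\log n).
\]
The presentation $B\mu_n=[\mathbb G_m/\mathbb G_m]$ gives $T_f=[\cO\xrightarrow{\,n\,}\cO]$, in degrees $-1,0$ and of weight zero. The differential is an isometry if the generators have norms $n$ and $1$ respectively. So $\hch(\overline T_f)=a(2\log n)$ and $\hTd_\mu(\overline T_f)=1+a(\log n)$. The $R$-term vanishes.

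The inertia stack has one copy of $S\times B\mu_n$ for each complex $n$-th root of unity $z$, and $S$ is a regular alteration of degree $n$ of each copy. The right side of \eqref{eq:main} is therefore
\[
\frac1n\sum_{z^n=1}\sum_jz^j\bigl(\widehat c_1(\overline E{}^{(j)})+(0,\rk E^{(j)}\log n)\bigr)=\widehat\lambda(\overline E).\qedhere
\]
\end{proof}

\subsection{Divisors and zero sections}

An alteration need not be transverse to a given substack. We begin with two cases in which this causes no difficulty.

\begin{prop}\label{prop:koszul}
Let $\cY\subset\cX$ be an admissible closed embedding, defined by a regular section $s$ of a bundle $W$. Assume one of the following:
\begin{enumerate}
\item[(a)] $W$ is a line bundle;
\item[(b)] $\cX=\PP(V\oplus\cO)$ for a bundle $V$ on $\cY$, and $s$ is the tautological section of $W=V(1)$.
\end{enumerate}
Then $\delta_\cX\bigl([\cO_\cY]\cdot\xi\bigr)=\delta_\cY(\xi|_\cY)$ for every $\xi\in K(\cX)$.
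\end{prop}

\begin{proof}
We may assume that $\xi$ is the class of a bundle $E$. Choose metrics, taking the one on $W$ to be everywhere defined and conjugation invariant. We claim that, for every class $\alpha$ on $I\cX$,
\begin{equation}\label{eq:eulerstack}
\pair{\widehat c_{\mathrm{top}}(\overline W_0)\alpha}{I\cX}=\pair{\alpha}{I\cY}+\Bigl(0,\int_{IX_b}\gamma(s_0)\,\omega(\alpha)\Bigr).
\end{equation}
By Lemma \ref{lem:inertia}, the section $s_0$ is regular, and its zero locus is the regular stack $I\cY$. We work on one component $\cZ$ of $I\cX$. If $W_0$ has rank zero there, then $\cZ\subset I\cY$ and the claim is trivial. Otherwise, case (a) follows from Lemma \ref{lem:divisor}.

In case (b), $\cZ=\PP((V\oplus\cO)_j)$ is a projective bundle over a component $\cZ'$ of $I\cY$. Choose a regular alteration $Z'\to\cZ'$. Then $Z=\cZ\times_{\cZ'}Z'$ is a regular alteration of $\cZ$ of the same degree. The pullback of $s_0$ is a regular section, whose zero scheme is $Z'$ if $j=0$ and is empty otherwise. Formula \eqref{eq:euler} on $Z$, divided by the degree, proves the claim.

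Apply \eqref{eq:eulerstack} to $\alpha=\hch_\mu(\overline E)\hTd_\mu(\overline T_{\cX/S})\hTd_\mu(\overline W)^{-1}$. The triangle $T_{\cY/S}\to T_{\cX/S}|_\cY\to W|_\cY$ and \eqref{eq:BC} give
\[
\alpha|_{I\cY}=\hch_\mu(\overline E)\hTd_\mu(\overline T_{\cY/S})+a\bigl(\ch_\mu(\overline E)\,\widetilde{\Td}_\mu\,\Td_\mu(\overline W)^{-1}\bigr).
\]
Together with \eqref{eq:koszulclass}, this shows that
\begin{multline*}
\sum_k(-1)^k\pair{\hch_\mu(\Lambda^k\overline W{}^*\otimes\overline E)\hTd_\mu(\overline T_{\cX/S})}{I\cX}
-\pair{\hch_\mu(\overline E)\hTd_\mu(\overline T_{\cY/S})}{I\cY}\\
=\Bigl(0,\ \int_{IX_b}\ch_\mu(\overline E)\frac{\Td_\mu(\overline{TX_b})}{\Td_\mu(\overline W)}\gamma(s_0)
+\int_{IY_b}\ch_\mu(\overline E)\frac{\widetilde{\Td}_\mu}{\Td_\mu(\overline W)}\Bigr).
\end{multline*}
The same calculation in cohomology, with the additivity of $R_\mu$, shows that the $R$-terms in \eqref{eq:main} contribute
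\[
\Bigl(0,-\int_{IY_b}\ch_\mu(E)\Td_\mu(TY_b)R_\mu(W)\Bigr)
\]
to the difference of the right sides. For general $b$ the section $s$ is transverse on $X_b$. By \eqref{eq:immersion} and \eqref{eq:koszulcurrent}, the total difference of the right sides is thus $(0,-\log\|\sigma\|_Q^2)$. Since the Koszul complex is a resolution on all of $\cX$, this equals $\sum_k(-1)^k\widehat\lambda(\Lambda^k\overline W{}^*\otimes\overline E)-\widehat\lambda(\overline E|_\cY)$.
\end{proof}

\subsection{General case}

The remaining step is deformation to the normal cone; compare \cite{BGS90,KR01,MTTW25}.

\begin{thm}\label{thm:embedding}
For every admissible closed embedding $i\colon\cY\to\cX$, we have $\delta_\cX\circ i_*=\delta_\cY$.
\end{thm}

\begin{proof}
Let $N$ be the normal bundle, and let $\cM$ be the blow-up of $\cX\times\PP^1$ along $\cY\times\infty$. It contains the regular divisors $\cX_0=\cX\times0$ and $\cP=\PP(N\oplus\cO)$. The embeddings of these divisors in $\cM$ are admissible, and so is the zero section $e\colon\cY\to\cP$.

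There is a closed embedding $j\colon\cY\times\PP^1\to\cM$ that meets $\cX_0$ transversely in $\cY\times0$, and meets $\cP$ transversely in $\cY\times\infty=e(\cY)$. For $\eta\in K(\cY)$, put $\xi=j_*(\eta\boxtimes1)$. Then
\[
\xi|_{\cX_0}=i_*\eta,\qquad\xi|_\cP=e_*\eta.
\]
The sections $0$ and $\infty$ have the same class in $K(\PP^1_\Z)$. Hence the projection formula gives $[\cO_{\cX_0}]\cdot\xi=[\cO_\cP]\cdot\xi$. By Proposition \ref{prop:koszul}(a),
\[
\delta_\cX(i_*\eta)=\delta_\cM([\cO_{\cX_0}]\cdot\xi)=\delta_\cM([\cO_\cP]\cdot\xi)=\delta_\cP(e_*\eta).
\]
The last term is $\delta_\cY(\eta)$, by Proposition \ref{prop:koszul}(b) applied to the pullback of $\eta$ to $\cP$.
\end{proof}

\section{Uniqueness and the arithmetic Riemann-Roch theorem}\label{sec:proof}

We now prove Theorem \ref{thm:unique}, in the following form.

\begin{thm*}[= Theorem \ref{thm:unique}]
A family of homomorphisms $\delta_\cX\colon K(\cX)\to A$ to a $\Q$-vector space is zero if it is compatible with admissible closed embeddings and vanishes on every $S\times B\mu_n$.
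\end{thm*}

In the next two subsections, $\delta$ is any family compatible with admissible closed embeddings.

\subsection{Products with projective space}

\begin{lemma}\label{lem:product}
If $\cX$ is admissible and $\pi\colon\cX\times\PP^m\to\cX$ is the projection, then $\delta_{\cX\times\PP^m}=\delta_\cX\circ\pi_!$.
\end{lemma}

\begin{proof}
By \eqref{eq:projbundle}, $K(\cX\times\PP^m)$ is generated by the classes $\xi\boxtimes[\cO_{\PP^k}]$, where $\xi\in K(\cX)$ and $\PP^k$ is a linear subspace. The direct image of such a class is $\xi$. By compatibility with embeddings, $\delta$ takes on it the value $d_k=\delta_{\cX\times\PP^k}(\xi\boxtimes1)$. We show by induction on $k$ that $d_k=d_0$.

Let $k\ge1$, and let $v\colon\PP^k_\Z\to\PP^M_\Z$ be the quadratic Veronese embedding. In $K(\PP^M_\Z)$ we can write $v_*1=\sum_{l\le k}a_l[\cO_{\PP^l}]$ with $a_l\in\Z$. Comparing degrees gives $a_k=2^k$, and comparing Euler characteristics gives $\sum_la_l=1$. Compatibility with the embedding $\operatorname{id}_\cX\times v$ and the inductive hypothesis give
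\[
d_k=\sum_{l\le k}a_ld_l=2^kd_k+(1-2^k)d_0.
\]
Since $A$ is a $\Q$-vector space, $d_k=d_0$.
\end{proof}

\subsection{Representable morphisms}

\begin{prop}\label{prop:representable}
Let $h\colon\cY\to\cX$ be an admissible representable morphism. Assume that $\cY$ has a quasi-finite $S$-morphism to a scheme $M$ projective over $S$. Then $\delta_\cX\circ h_!=\delta_\cY$.
\end{prop}

\begin{proof}
The morphism $\cY\to\cX\times_SM$ is representable, proper, and quasi-finite, hence finite. Let $L$ be the pullback to $\cY$ of a sufficiently high power of an ample line bundle on $M$. Then $L$ is very ample relative to $h$. Choose a vector bundle $V$ on $\cX$ with a surjection $V^*\to h_*L$. We obtain a closed embedding
\[
i\colon\cY\to\PP(V),\qquad i^*\cO(1)=L,
\]
over $\cX$.

On a quasi-projective scheme over $\Z$, the difference between $1$ and the class of a line bundle is nilpotent in the Grothendieck ring of vector bundles. Since $L$ comes from $M$, there is an $m\ge1$ with $(1-[L^{-1}])^m=0$ in $K(\cY)$.

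Let $\eta\in K(\cY)$, and represent $i_*\eta$ by a polynomial $\xi(t)\in K(\cX)[t]$ as in \eqref{eq:projbundle}. By the projection formula, $(1-t)^m$ annihilates $i_*\eta$. Hence there is a polynomial $\xi'(t)$ with
\begin{equation}\label{eq:transfer}
(1-t)^m\,\xi(t)=p_V(t)\,\xi'(t)\quad\text{in }K(\cX)[t].
\end{equation}
Consider the two linear embeddings
\[
\PP(V)\xrightarrow{\ u\ }\PP(V\oplus\cO^m)\xleftarrow{\ u'\ }\PP(\cO^m)=\cX\times\PP^{m-1}.
\]
The map $u_*$ is multiplication by $(1-t)^m$, and $u'_*$ is multiplication by $p_V(t)$. So \eqref{eq:transfer} says that
\begin{equation}\label{eq:moved}
u_*i_*\eta=u'_*\xi',
\end{equation}
where $\xi'$ is now regarded as a class on $\cX\times\PP^{m-1}$. Pushing \eqref{eq:moved} forward to $\cX$ gives $h_!\eta=\pi_!\xi'$.

The embeddings $u\circ i$ and $u'$ are admissible. By \eqref{eq:moved} and Lemma \ref{lem:product},
\[
\delta_\cY(\eta)=\delta_{\cX\times\PP^{m-1}}(\xi')=\delta_\cX(\pi_!\xi')=\delta_\cX(h_!\eta).\qedhere
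\]
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $\cX$ be admissible. By Proposition \ref{prop:generators}, it suffices to show that $\delta_\cX(h_!\eta)=0$, where $Y$ is a test scheme and $h\colon Y\times B\mu_n\to\cX$ is representable. Let $\mu_n$ act on $\PP^1$ by multiplication, and consider the projective line bundle
\[
\rho\colon\cY=Y\times[\PP^1/\mu_n]\longrightarrow Y\times B\mu_n.
\]
The arithmetic orbifold $\cY$ is of both types (E) and (Q). The map $z\mapsto z^n$ gives a quasi-finite morphism $\cY\to Y\times\PP^1$. Hence Proposition \ref{prop:representable} applies to both
\[
h\rho\colon\cY\to\cX\qquad\text{and}\qquad\tau\colon\cY\to S\times B\mu_n,
\]
where $\tau$ is the natural map. Since $\rho_!\rho^*\eta=\eta$, we obtain
\[
\delta_\cX(h_!\eta)=\delta_\cY(\rho^*\eta)=\delta_{S\times B\mu_n}(\tau_!\rho^*\eta)=0.\qedhere
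\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:numerical}]
By Lemma \ref{lem:additive}, the difference between the two sides of \eqref{eq:main} defines homomorphisms $\delta_\cX\colon K(\cX)\to\widehat A(S)$. They satisfy the hypotheses of Theorem \ref{thm:unique}, by Theorem \ref{thm:embedding} and Lemma \ref{lem:point}. So they vanish.

The corollary follows by applying $\hdeg$. On $\widehat A(\Spec\Z[1/N])$, this map is well defined modulo $\sum_{p\mid N}\overline\Q\log p$.
\end{proof}

\begin{rmk}\label{rmk:wild}
Without tameness, the left side of Corollary \ref{cor:numerical} has no additive analogue. Let $G$ be the constant group $\Z/2$ over $\Spec\Z$. Suppose that $\widehat\chi$ were defined for Hermitian coherent sheaves on $BG$, additive in exact sequences with induced metrics, and subject to Theorem \ref{thm:analytic}(1). For a $G$-lattice $M$ of rank one, the sequence $0\to M\xrightarrow{2}M\to\mathbb F_2\to0$ would give $\widehat\chi(\mathbb F_2)=\rk(M^G)\log2$. The trivial lattice and the sign lattice give different values.
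\end{rmk}

\section{An Example}\label{sec:example}

We illustrate Corollary \ref{cor:numerical} on the simplest orbifolds that are not global quotients. Determinants on these surfaces can also be studied through conical singularities \cite{Kal21}. Our purpose is to show where each term comes from in the arithmetic formula.

Let $m\ne n$ be coprime positive integers, and let
\[
\cX=\PP(m,n)=[(\mathbb A^2_\Z\smallsetminus0)/\mathbb G_m].
\]
This is an arithmetic orbifold of type (E) over $\Z$, with no prime inverted. Put $L=\cO(1)$, and let $x\in\Gamma(L^m)$ and $y\in\Gamma(L^n)$ be the coordinates. Give $L$ the metric for which $\|x\|^2+\|y\|^2=1$. The tangent complex is
\[
T_f=[\cO\xrightarrow{(mx,\,ny)}L^m\oplus L^n].
\]
Exterior multiplication by $(mx,ny)$ gives a morphism $T_f\to L^{m+n}$, which is an isomorphism over $\Q$. We use it to define the K\"ahler metric on $X=\cX(\C)$.

Take $E=\cO$ with the trivial metric, and let $\Delta=\bar\partial^*\bar\partial$ act on functions. Since $R\Gamma(\cX,\cO)=\Z$, we have
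\[
\widehat\chi(\cX,\overline\cO)=\frac12\log\frac{\det{}'\Delta}{\operatorname{vol}X}.
\]

We begin with the identity sector. The function $w=\|x\|^2$ pushes $c_1(\overline L)$ forward to the measure $(mw+n(1-w))^{-2}dw$ on $[0,1]$. On $\dv x$, the section $y$ trivializes $L^n$ and has norm one. Lemma \ref{lem:divisor} therefore gives
\[
\hdeg\pair{\widehat c_1(\overline L)^2}{\cX}=-\frac1{2m}\int_0^1\frac{\log w\,dw}{(mw+n(1-w))^2}=\frac{\log m-\log n}{2mn(m-n)}.
\]
The cone of $T_f\to L^{m+n}$ is a twist of the Koszul complex of $(mx,ny)$. It is acyclic over $\Q$, so its arithmetic Chern character is its localized Chern character on the finite fibers \cite[\S2]{GS92}. Thus $\widehat c_2(\overline T_f)$ is the cycle of zeros of $(mx,ny)$. These zeros form $B\mu_m$ over $\Z/m$ and $B\mu_n$ over $\Z/n$. Since $\Td_2=(c_1^2+c_2)/12$ and $\deg TX=(m+n)/mn$, the identity sector contributes
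\[
\frac{(m+n)^2(\log m-\log n)}{24mn(m-n)}+\frac{\log m}{12m}+\frac{\log n}{12n}-\frac{m+n}{mn}\Bigl(\zeta'(-1)-\frac1{24}\Bigr),
\]
where $\zeta(u)$ is the Riemann zeta function.

There are $m-1$ twisted sectors over $\dv y=B\mu_m$. On each of them, the weight zero part of $T_f$ is $[\cO\xrightarrow{m}\cO]$, and the moving part is $L^n$ with its norm multiplied by $m$. On the alteration $\Spec\Z\to B\mu_m$, these have arithmetic degrees $\log m$ and $-\log m$. The eigenvalue $z$ on the moving part runs through the nontrivial $m$-th roots of unity, and $R(z,0)=2i\operatorname{Im}\zeta'(z,0)$. These sectors contribute
\[
\frac1m\sum_{z^m=1,\ z\ne1}\frac1{1-z^{-1}}\Bigl(\frac{\log m}2-\frac{\log m}{1-z}-i\operatorname{Im}\zeta'(z,0)\Bigr).
\]
The sectors over $\dv x$ give the same expression with $n$ in place of $m$.

Using $\sum(1-z^{-1})^{-1}=(m-1)/2$ and $\sum|1-z|^{-2}=(m^2-1)/12$, we conclude that
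\begin{equation}\label{eq:spindle}
\frac12\log\frac{\det{}'\Delta}{\operatorname{vol}X}
=\frac{(m+n)^2}{24mn}\cdot\frac{\log m-\log n}{m-n}-\frac{m+n}{mn}\Bigl(\zeta'(-1)-\frac1{24}\Bigr)+c(m)+c(n),
\end{equation}
where
\[
c(m)=-\frac{m^2-3m+1}{12m}\log m-\frac1{2m}\sum_{k=1}^{m-1}\cot\Bigl(\frac{\pi k}m\Bigr)\operatorname{Im}\zeta'(e^{2\pi ik/m},0).
\]
For $m=n=1$, the same calculation applies with $(\log m-\log n)/(m-n)$ replaced by $1$. It gives $\frac14-2\zeta'(-1)$, the classical value for $\PP^1$, where $\Delta$ has the eigenvalues $k(k+1)$ with multiplicities $2k+1$.

\appendix

\section{Artin induction for linearly reductive group schemes}

In this appendix we extend Artin's induction theorem to the stabilizers that occur in tame stacks. Induction means direct image along $B\mu_n\to BG$.

\begin{lemma}\label{lem:artin}
Let $G$ be a finite linearly reductive group scheme over an algebraically closed field. Its rational representation ring is spanned by representations induced from characters of subgroups isomorphic to some $\mu_n$.
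\end{lemma}

\begin{proof}
The pairing $\dim\operatorname{Hom}_G$ is nondegenerate. By Frobenius reciprocity, it suffices to show that a representation is determined by its restrictions to the subgroups $\mu_n$. This is true for a diagonalizable group with character group $M$. Indeed, its representation ring is $\Z[M]$, and every complex character of $M$ factors through a cyclic quotient.

In general, $G=\Delta\rtimes H$, where $\Delta$ is connected and diagonalizable and $H$ is constant of order prime to the characteristic \cite[\S2]{AOV08}. Let $M$ be the character group of $\Delta$. Its order is prime to $|H|$. A representation $V=\bigoplus_{\nu\in M}V_\nu$ is determined by the action of the stabilizer of each $\nu$ on $V_\nu$. Hence it is determined by the Brauer traces $\operatorname{tr}(h\mid V_\nu)$, for $h\in H$ and $\nu\in M^h$.

Fix $h$. The subgroup $\Delta^h\times\langle h\rangle$ is diagonalizable. The character group of $\Delta^h$ is $M/(h-1)M$, and $M^h\to M/(h-1)M$ is bijective by coprimality. For $\nu\in M^h$, the corresponding weight space of $\Delta^h$ is therefore the sum of $V_\nu$ and of spaces $V_{\nu'}$ that $h$ permutes without fixing any. The Brauer trace of $h$ on this weight space is $\operatorname{tr}(h\mid V_\nu)$. So $V$ is determined by its restrictions to diagonalizable subgroups, and the first case applies.
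\end{proof}

\end{document}
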